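\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vol}{\operatorname{Vol}}

\begin{document}

\title[Ricci-flat metrics on complexified homogeneous spaces]{Complete Ricci-flat K\"ahler metrics on complexifications of compact homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53C25; Secondary: 32Q25, 32M10, 53C30}
\keywords{Ricci-flat K\"ahler metrics, homogeneous spaces, Cheng-Yau metrics, simplicial complexes of subalgebras}

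\begin{abstract}
We give a topological criterion for the complexification of a compact homogeneous space to carry a complete Ricci-flat K\"ahler metric with Euclidean volume growth: it suffices that the simplicial complex of intermediate subalgebras is not contractible. As an application, we obtain such metrics on the tangent bundles of quaternionic flag manifolds, complex Stiefel manifolds and Aloff-Wallach spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K=K_0\times T$, where $K_0$ is a compact connected semisimple Lie group and $T$ is a torus, possibly trivial. Let $L\subset K$ be a closed subgroup and $M=K/L$, of dimension $n\ge1$. Denote by $\fk,\fk_0,\ft,\fl$ the corresponding Lie algebras. We assume that
\begin{equation}\label{standard}
\fk_0+\fl=\fk,\qquad \fl\cap\ft=0,\qquad \text{the normalizer of $\fl$ in $\fk$ is }\ \bar\fl:=\fl\oplus\ft .
\end{equation}
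Every simply connected compact homogeneous space can be presented in this way (cf. Section 7.1). Let $G$ and $H$ be the complexifications of $K$ and $L$, and put
$$X=G/H .$$
This is an affine manifold of complex dimension $n$, diffeomorphic to the tangent bundle of $M$. It has a $G$-invariant volume form $dV$, which is locally the squared modulus of a holomorphic $n$-form. It is therefore natural to ask for which $M$ the manifold $X$ carries a complete $K$-invariant Ricci-flat K\"ahler metric. The following cases are known.

\begin{theo}\label{known}
The complexification of $M$ carries a complete invariant Ricci-flat K\"ahler metric if $M$ is
\begin{enumerate}
\item a compact symmetric space of rank one \cite{St};
\item a Hermitian symmetric space of compact type \cite{BG} or, more generally, an adjoint orbit of a compact group \cite{Kr,Biq,Ko};
\item an irreducible compact symmetric space of rank two \cite{BD,Ng}.
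\end{enumerate}
\end{theo}

For symmetric spaces of any rank, Bielawski \cite{Bie} solved the Ricci-flat equation without establishing completeness; see also \cite{AK,Ng2}. The metrics in (1) come from an ordinary differential equation and those in (2) from hyperk\"ahler geometry. Those in (3) are perturbations of an asymptotic model. General existence theorems, such as \cite{CH} and the recent \cite{Cone}, also take a Calabi-Yau cone as their input. For a general $M$ no candidate for the cone is available, and the equation reduces neither to an ordinary differential equation nor to a real Monge-Amp\`ere equation.

In this paper we show that existence follows from the topology of a finite complex. Let
$$\cQ=\{\fq\ |\ \fq\text{ is an ${\rm Ad}(L)$-invariant subalgebra with }\bar\fl\subsetneq\fq\subsetneq\fk\}.$$
This set is finite (cf. Lemma \ref{finite}). Let $\Delta$ be the simplicial complex whose simplices are the chains $\fq_1\subsetneq\dots\subsetneq\fq_j$ in $\cQ$. The empty complex counts as non-contractible.

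\begin{theo}\label{main}
Assume that $\Delta$ is not contractible. Then there is a smooth $K$-invariant strictly plurisubharmonic function $\psi$ on $X$ such that
\begin{equation}\label{CY}
(\ddb\psi)^n=dV ,
\end{equation}
and the Ricci-flat K\"ahler metric $\ddb\psi$ is complete and has Euclidean volume growth. If moreover $\Delta\ne\emptyset$, there are uncountably many such metrics, no two of which are proportional.
\end{theo}

The complex $\Delta$ was introduced by B\"ohm \cite{Bo} for a different purpose. For connected $L$ and trivial $T$, he proved that $M$ itself has an invariant Einstein metric if $\Delta$ is not contractible, extending the theorem of Wang and Ziller \cite{WZ} for $\Delta=\emptyset$. By Theorem \ref{main}, the same hypothesis gives a complete Ricci-flat metric on the tangent bundle of $M$. As an application, we prove

\begin{theo}\label{examples}
The complexification of each of the following spaces carries a complete Ricci-flat K\"ahler metric with Euclidean volume growth. Here $N=n_1+\dots+n_b$ and $b\ge2$.
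\begin{enumerate}
\item The flag manifolds $Sp(N)/\prod Sp(n_j)$, $F_4/Spin(8)$, and $SO(N)/\prod SO(n_j)$ with all $n_j\ge3$.
\item The spaces $SU(N)/L_0$, where $L_0$ is closed and connected and $\prod SU(n_j)\subset L_0\subset S(\prod U(n_j))$. These include the complex Stiefel manifolds and the Aloff-Wallach spaces.
\item The spaces $K_0/L_0$, where $L_0$ is connected and its Lie algebra is a maximal subalgebra of $\fk_0$.
\end{enumerate}
For $F_4/Spin(8)$, and in (1) and (2) when $b\ge3$, there are uncountably many pairwise non-proportional such metrics.
\end{theo}

Case (3), where $\Delta$ is empty, contains the irreducible symmetric spaces of compact type. The main difficulty in Theorem \ref{main} arises when $\Delta$ is not empty. Then $X$ fibers over smaller homogeneous spaces, and approximate solutions can degenerate along any of these fibrations. We do not decide existence when $\Delta$ is contractible, and the criterion is not a necessary condition (cf. Remark \ref{limits}).

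Our proof shares one ingredient with the method used by Li, Tian and Zhu \cite{LTZ} for singular K\"ahler-Einstein metrics on group compactifications, following \cite{AL,De}. On the open orbit, invariant potentials are convex functions. One can therefore disregard the boundary, and the problem becomes that of keeping a family of convex functions from degenerating. In \cite{LTZ} this is achieved by a barycenter condition. Here there is no polytope, but convexity along one-parameter subgroups survives. It forces every degeneration to take place along a subalgebra in $\cQ$ (cf. Proposition \ref{long}).

We apply this to the Cheng-Yau metrics of a family of domains parametrized by the cone over $\Delta$. If all of them degenerated, we would obtain a contraction of $\Delta$; this last step is modelled on B\"ohm's argument. The remaining metrics converge after rescaling, and completeness passes to the limit by a gradient estimate. Ricci-flat limits of rescaled Cheng-Yau metrics also appear in \cite{Cusp}, where the Ricci-flat metric is known in advance.

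The paper is organized as follows. Section 2 collects facts on $X$ and its invariant functions. In Section 3 we describe the degenerations of invariant pseudoconvex domains. In Section 4 we construct the family of Cheng-Yau metrics and prove a compactness result for it. A non-collapsing estimate is proved in Section 5. Theorem \ref{main} is proved in Section 6, and Theorem \ref{examples} in Section 7.

\section{Preliminaries on complexified homogeneous spaces}

\subsection{Intermediate subalgebras}

Fix an ${\rm Ad}(K)$-invariant inner product on $\fk$ and let $\fp=\bar\fl^{\perp}$. By \eqref{standard}, no non-zero vector of $\fp$ commutes with $\fl$. Hence
\begin{equation}\label{bracket}
[\fl,E]=E\quad\text{for every $\fl$-submodule }E\subset\fp .
\end{equation}
If $\fa\supset\fl$ is a subalgebra with $\fa+\ft=\fk$, then $\fa\supset[\fk,\fk]=\fk_0$. Thus by \eqref{standard},
\begin{equation}\label{generate}
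\fa\supset\fl\ \text{ and }\ \fa+\ft=\fk\quad\Longrightarrow\quad\fa=\fk .
\end{equation}
In particular $\fp\neq0$. The following lemma is essentially contained in \cite{Bo}.

\begin{lemm}\label{finite}
The set $\cQ$ is finite. For each $\fq\in\cQ\cup\{\bar\fl\}$, the subgroup $L_\fq$ generated by $L$ and $\exp\fq$ is closed, with Lie algebra $\fq$.
\end{lemm}

\begin{proof}
Since $\fq^\perp\subset\fp$ has no non-zero $\fl$-fixed vector, $\fq$ is its own normalizer. This gives the second statement.

If $\cQ$ were infinite, a sequence of distinct $\fq_j\in\cQ$ would converge to a subalgebra $\fq\supset\bar\fl$. Write $\fq_j$ as the graph of $A_j:\fq\to\fq^\perp$. A limit $A$ of $A_j/|A_j|$ is non-zero, vanishes on $\fl$, and satisfies $A[x,y]=[x,Ay]-[y,Ax]$. The algebra $\fq$ is reductive and $\fq^\perp$ is a semisimple module without invariants, so $H^1(\fq,\fq^\perp)=0$. Hence $Ax=[x,v]$ for some $v\in\fq^\perp$. Then $v$ commutes with $\fl$, so $v=0$, a contradiction.
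\end{proof}

Let $H_\fq$ be the complexification of $L_\fq$, and let $o=eH\in X$. Mostow's theorem \cite{Mo} gives a diffeomorphism $K\times_{L_\fq}\fq^\perp\to G/H_\fq$, and in particular $G=K\exp(i\fq^\perp)H_\fq$. The map $X\to G/H_{\bar\fl}$ is a principal bundle whose group is a finite quotient of $T^{\mathbb C}$. Therefore
\begin{equation}\label{mostow}
K\times_L(\fp\oplus\ft)\to X,\qquad [k,\xi+\tau]\mapsto k\exp(i(\xi+\tau))o,
\end{equation}
is a diffeomorphism as well.

For $g=k\exp(i\eta)\in G$, with $k\in K$ and $\eta\in\fk$, put $|g|=|\eta|$. This function is $K\times K$-invariant. The sets
$$B_r=\{go\ |\ |g|\le r\},\qquad r>0,$$
are compact neighborhoods of $M=Ko$.

Let $\vartheta\in\Lambda^n\fk^*$ be the pull-back of a volume element of $\fk/\fl$. The group $H$ preserves $\vartheta$ up to sign, so $\vartheta$ defines a $G$-invariant holomorphic $n$-form on $X$ up to sign. Its squared modulus is $dV$.

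\subsection{Invariant plurisubharmonic functions}

The conjugation of $G$ with respect to $K$ induces an anti-holomorphic involution
$$\sigma(k\exp(i\eta)o)=k\exp(-i\eta)o$$
of $X$, which preserves $dV$. From now on, \emph{invariant} means invariant under both $K$ and $\sigma$.

\begin{lemm}\label{convex}
Let $u_0$ be a smooth invariant plurisubharmonic function on $X$ with $u_0(o)<1$. Let $u$ be a smooth invariant plurisubharmonic function on $D=\{u_0<1\}$.
\begin{enumerate}
\item For $\eta\in\fk$, the set of $t\in\mathbb R$ with $\exp(it\eta)o\in D$ is a symmetric interval, and $u(\exp(it\eta)o)$ is even and convex on it. If $\ddb u$ is a K\"ahler metric, the second derivative is twice the squared length of the vector field $\eta$.
\item Let $\xi\in\fp$, $\tau\in\ft$ and $x=\exp(i(\xi+\tau))o\in D$. Then the points $\exp(i\tau)o$ and $\exp(i\xi/2)o$ lie in $D$, and the values of $u$ there are at most $u(x)$.
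\end{enumerate}
\end{lemm}

\begin{proof}
We apply each argument first to $u_0$, to see that the points lie in $D$, and then to $u$.

The function $u(\exp(z\eta)o)$ is subharmonic and independent of ${\rm Re}\,z$. Together with $\sigma$-invariance, this gives (1).

Since $\xi$ and $\tau$ commute, $U(s,t)=u(\exp(is\xi+it\tau)o)$ is even and convex for the same reason. The point $\exp(i\tau)o$ is fixed by $L$. So $\partial_sU(0,1)$ is an $L$-invariant linear function of $\xi\in\fp$, and it vanishes. Hence $U(0,1)\le U(1,1)$, and
$$U(\tfrac12,0)\le\tfrac12\big(U(1,1)+U(0,-1)\big)\le U(1,1).\qedhere$$
\end{proof}

\begin{lemm}\label{growth}
Let $v$ be a vector in a real orthogonal representation of $K$. Let $E\subset\fk$ be a subspace such that $\xi v\ne0$ for all $\xi\in E\setminus\{0\}$. Then there is $c>0$ such that $|\exp(i\xi)v|^2\ge ce^{c|\xi|}$ for all $\xi\in E$.
\end{lemm}

\begin{proof}
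For a unit vector $\xi\in E$, let $\mu$ be the spectral measure of the Hermitian operator $i\xi$ at $v$. It is symmetric, its support is uniformly bounded, and its second moment $|\xi v|^2$ is uniformly positive. Thus $\mu(\{|\lambda|\ge c\})\ge c$ for some uniform $c>0$. Now use $|\exp(iR\xi)v|^2=\int\cosh(2R\lambda)\,d\mu$.
\end{proof}

By the Mostow-Palais theorem, there are vectors $v$ and $v_\fq$, for $\fq\in\cQ\cup\{\bar\fl\}$, in real orthogonal representations of $K$ with stabilizers $L$ and $L_\fq$. Their $G$-orbits in the complexified representations are closed and isomorphic to $X$ and $G/H_\fq$. Put
$$w(go)=|gv|^2-|v|^2,\qquad w_\fq(go)=|gv_\fq|^2-|v_\fq|^2 .$$
These functions are invariant, plurisubharmonic and non-negative. The function $w$ is a strictly plurisubharmonic exhaustion of $X$, and $w_\fq$ is the pull-back of one on $G/H_\fq$. After rescaling the vectors, we may assume
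\begin{equation}\label{small}
w+\sum_{\fq\in\cQ}w_\fq\le\tfrac12\quad\text{on }B_2 .
\end{equation}

\section{Degenerations of invariant pseudoconvex domains}

\begin{defi}
An open set $\Omega\subset X$ containing $M$ is admissible if it is pseudoconvex and $K$-invariant, and if for all $\eta\in\fk$,
$$\exp(i\eta)o\in\Omega\ \Longrightarrow\ \exp(it\eta)o\in\Omega\quad\text{for }|t|\le1 .$$
\end{defi}

By Lemma \ref{convex}, the non-empty sets $\{u<t\}$ considered there are admissible.

Let $\Omega$ be admissible and let $W\subset G$ be its preimage. Then $W$ is pseudoconvex and connected. The group $\{g\in G\,|\,Wg=W\}$ is closed and contains $H$. Hence
$$\fa(\Omega)=\{\xi\in\fk\ |\ W\exp(z\xi)=W\text{ for all }z\in\mathbb C\}$$
is an ${\rm Ad}(L)$-invariant subalgebra containing $\fl$. It equals $\fk$ exactly when $\Omega=X$.

\subsection{Long directions}

\begin{lemm}\label{cross}
Let $\Omega$ be admissible, with $B_r\subset\Omega$ and $\exp(i\xi)o\in\Omega$ for some $\xi\in\fk$. Then
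$$g\exp(z\xi)o\in\Omega\qquad\text{whenever }\ |g|\le r/2,\quad|{\rm Im}\,z|\le 1/2 .$$
\end{lemm}

\begin{proof}
Write $g=k\exp(i\eta/2)$ with $|\eta|\le r$, and let $S$ be the closure of $\exp(\mathbb R\xi)$. The set
$$\{(z',z)\in\mathbb C^2\ |\ \exp(z'\eta)\,s\,\exp(z\xi)o\in\Omega\ \text{ for all }s\in S\}$$
is open, pseudoconvex and invariant under real translations. By Bochner's tube theorem \cite{Ho}, the components of its base are convex. The base contains the segments $[0,1]\times\{0\}$ and $\{0\}\times[-1,1]$. Hence it contains $\{\frac12\}\times[-\frac12,\frac12]$.
\end{proof}

\begin{lemm}\label{limit}
Let $\Omega_j$ be admissible domains containing a fixed $B_r$, and put
$$\Omega=\bigcup_{l}{\rm Int}\Big(\bigcap_{j\ge l}\Omega_j\Big).$$
Then $\Omega$ is admissible, and each compact subset of $\Omega$ lies in $\Omega_j$ for large $j$. Moreover, if $\exp(iR_j\xi_j)o\in\Omega_j$ with $R_j\to\infty$ and $\xi_j\to\xi$ in $\fk$, then $\xi\in\fa(\Omega)$.
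\end{lemm}

\begin{proof}
Pseudoconvexity is preserved by interiors of intersections and by increasing unions. For $0<|t|\le1$, the homeomorphism $k\exp(i\eta)\mapsto k\exp(it\eta)$ of $G$ maps the preimage $W_j$ of $\Omega_j$ into itself. So it also maps the preimage $W$ of $\Omega$ into itself. This proves that $\Omega$ is admissible, and the statement on compact subsets is immediate.

Fix $z\in\mathbb C$. By Lemma \ref{cross}, for large $j$ we have $g\exp(z\xi_j)\in W_j$ for all $|g|\le r/2$. Thus if $|g|<r/2$, a fixed neighborhood of $g\exp(z\xi)$ lies in $W_j$ for large $j$, and so $g\exp(z\xi)\in W$.

Consider on $W$ the Hartogs radius
$$\varrho(g)=\sup\{s\ |\ g\exp(z\xi)\in W\text{ for }|z|<s\}.$$
The set $\{(g,z)\in W\times\mathbb C\,|\,g\exp(z\xi)\in W\}$ is pseudoconvex, so $-\log\varrho$ is plurisubharmonic or identically $-\infty$ \cite[Section 2.6]{Ho}. It equals $-\infty$ on the open set $\{|g|<r/2\}$, and $W$ is connected. Hence $\varrho\equiv\infty$, that is, $\xi\in\fa(\Omega)$.
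\end{proof}

\subsection{Long subalgebras}

We call an admissible domain $\Omega\Subset X$ \emph{normalized} if $B_{1/2}\subset\Omega$ and $B_1\not\subset\Omega$. For a unit vector $\xi\in\fp$, put
$$r_\Omega(\xi)=\sup\{r\ |\ \exp(ir\xi)o\in\Omega\},$$
and define
$$\rho(\Omega)=\sup_{\xi\in\fp,\,|\xi|=1}r_\Omega(\xi),\qquad \ell_\fq(\Omega)=\inf_{\xi\in\fq\cap\fp,\,|\xi|=1}r_\Omega(\xi)\quad(\fq\in\cQ).$$

\begin{prop}\label{long}
\begin{enumerate}
\item There is $R_0$ such that, for every normalized $\Omega$, the $\fq\in\cQ$ with $\ell_\fq(\Omega)>R_0$ generate a proper subalgebra of $\fk$.
\item For every $R$ there is $R'$ such that each normalized $\Omega$ with $\rho(\Omega)>R'$ satisfies $\ell_\fq(\Omega)>R$ for some $\fq\in\cQ$.
\end{enumerate}
\end{prop}

\begin{proof}
Given a sequence of normalized domains $\Omega_j$, let $\Omega$ be its limit as in Lemma \ref{limit}, and let $\fa=\fa(\Omega)$. Since $B_1\not\subset\Omega_j$, we have $\Omega\neq X$ and $\fa\ne\fk$. By \eqref{generate},
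\begin{equation}\label{proper}
\fa+\ft\ne\fk .
\end{equation}

Suppose (1) fails. Since $\cQ$ is finite, there are a subset $\cQ'\subset\cQ$ generating $\fk$ and a sequence $\Omega_j$ with $\ell_\fq(\Omega_j)\to\infty$ for all $\fq\in\cQ'$. By Lemma \ref{limit}, $\fq\cap\fp\subset\fa$ for these $\fq$. Then the subalgebra $\fa+\ft$ contains every $\fq\in\cQ'$, which contradicts \eqref{proper}.

Suppose (2) fails. Then there is a sequence with $\rho(\Omega_j)\to\infty$ and $\ell_\fq(\Omega_j)\le R$ for all $\fq\in\cQ$. After passing to a subsequence, Lemma \ref{limit} gives a unit vector in $\fa\cap\fp$. By \eqref{proper}, $\fq=\fa+\ft$ belongs to $\cQ$. By \eqref{bracket},
$$\fq\cap\fp=[\fl,\fq\cap\fp]\subset[\fl,\fa]\subset\fa .$$
So the compact set $\{\exp(i\xi)o\,|\,\xi\in\fq\cap\fp,\ |\xi|\le R+1\}$ lies in $\Omega$, and hence in $\Omega_j$ for large $j$. This contradicts $\ell_\fq(\Omega_j)\le R$.
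\end{proof}

\section{A family of Cheng-Yau metrics}

\subsection{Construction}

Realize the cone over $\Delta$ as
$$C\Delta=\Big\{p=\sum_{\fq\in\cQ}t_\fq[\fq]\ \Big|\ t_\fq\ge0,\ \sum t_\fq\le1,\ \{\fq\,|\,t_\fq>0\}\text{ is a chain}\Big\}.$$
Then $\Delta$ is the subset where $\sum t_\fq=1$. If $\cQ=\emptyset$, then $C\Delta=\{0\}$. For $0<\delta\le1$ and $p\in C\Delta$, put
$$w_{\delta,p}=\delta w+\sum_{\fq\in\cQ}t_\fq\sum_{\fq'\in\cQ,\,\fq'\supset\fq}w_{\fq'},\qquad D=D_{\delta,p}=\{w_{\delta,p}<1\}.$$
By \eqref{small}, $B_2\subset D\Subset X$. By Lemma \ref{convex}, $1$ is a regular value of $w_{\delta,p}$. So $D$ is smoothly bounded and strictly pseudoconvex.

By the theorem of Cheng and Yau \cite{CY80} (see \cite{vC} for domains in manifolds), $D$ has a unique complete K\"ahler-Einstein metric with Ricci curvature $-1$. It has the form $\ddb\varphi$, where
$$(\ddb\varphi)^n=e^{\varphi}dV,\qquad\varphi=-(n+1)\log(1-w_{\delta,p})+O(1).$$
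We shall use the Schwarz lemma for volume forms \cite{MY} in the following form. Let $D'$ be a ball in $\mathbb C^n$ or another of these domains, and let $\omega'$ be its complete K\"ahler-Einstein metric with Ricci curvature $-1$. Then
\begin{equation}\label{schwarz}
\Phi^*(e^\varphi dV)\le(\omega')^n\quad\text{for every holomorphic map }\Phi:D'\to D .
\end{equation}

By uniqueness, $\varphi$ is invariant. By Lemma \ref{convex}, it attains its minimum on $M$. Put
$$\varepsilon=e^{\varphi(o)/n},\qquad\psi=\frac{\varphi-\varphi(o)}{\varepsilon},\qquad\omega=\ddb\psi .$$
Then $\omega$ is complete on $D$, and
\begin{equation}\label{approx}
\psi\ge\psi(o)=0,\qquad\omega^n=e^{\varepsilon\psi}dV,\qquad{\rm Ric}(\omega)=-\varepsilon\omega .
\end{equation}
We write $d$ for the $\omega$-distance from $o$, and $B_\omega(r)=\{d<r\}$. Finally put
$$m=\max_{B_1}\psi,\qquad\Omega=\Omega_{\delta,p}=\{\psi<m\}.$$
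By Lemma \ref{convex}, $\Omega$ is a normalized admissible domain, and $\Omega\Subset D$. Below, $C$ and $c$ denote positive constants that are independent of $\delta$ and $p$.

\subsection{Basic estimates}

\begin{lemm}\label{epsilon}
There are $\gamma,\delta_0>0$ such that $\varepsilon\le\delta^\gamma$ for all $\delta\le\delta_0$ and $p\in C\Delta$.
\end{lemm}

\begin{proof}
Let $\fq_1$ be the smallest element with $t_{\fq_1}>0$, and let $\xi\in\fq_1\cap\fp$ be a unit vector. If $p=0$, take any unit vector $\xi\in\fp$. Put $y=\exp(iR\xi)o$ and let $|g|\le2$. Every $w_{\fq'}$ occurring in $w_{\delta,p}$ satisfies $w_{\fq'}(gy)=w_{\fq'}(go)$, while $w(gy)\le Ce^{CR}$. By \eqref{small}, $gy\in D$ if $R=c\log(1/\delta)$ and $\delta$ is small.

Let $\{e_a\}$ be an orthonormal basis of $\fk$. For each set $I=\{a_1,\dots,a_n\}$ of indices, the map
$$\Phi_I(z)=\exp(z_1e_{a_1})\cdots\exp(z_ne_{a_n})y$$
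sends a ball of fixed radius into $D$. The density of $\Phi_I^*dV$ at $0$ is a fixed multiple of $|(\exp(iR\xi)\vartheta)(e_{a_1},\dots,e_{a_n})|^2$. Summing \eqref{schwarz} over $I$, we get
$$e^{\varphi(y)}\,|\exp(iR\xi)\vartheta|^2\le C .$$
An element of $\fk$ that annihilates $\vartheta$ normalizes $\fl$. So Lemma \ref{growth} applies to $\vartheta$ with $E=\fp$. Therefore $\varepsilon^n\le e^{\varphi(y)}\le Ce^{-cR}$, and the lemma follows.
\end{proof}

From now on we assume $\delta\le\delta_0$, so that $\varepsilon\le1$.

\begin{lemm}\label{basic}
\begin{enumerate}
\item If $0<a\le1/\varepsilon$, then $\psi\le a\,(e^{Cd/\sqrt a}-1)$ on $D$.
\item If $\eta\in\fk$, $\theta>0$ and $x'=\exp(i(1+\theta)\eta)o\in D$, then for all $k\in K$,
$$d(k\exp(i\eta)o)\le C\sqrt m+\sqrt{\psi(x')/\theta}.$$
In particular, $d\le C\sqrt m$ on $B_{1/2}$.
\item Let $\Phi$ be a holomorphic map from the unit ball of $\mathbb C^n$ into $\Omega$. Then the density of $\Phi^*dV$ at $0$ is at most $Cm^n$. In particular, $m\ge c$.
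\end{enumerate}
\end{lemm}

\begin{proof}
(1) The Riemannian Laplacian of $\psi$ is $2n$. So $\psi+a-nt^2$ is harmonic on $D\times\mathbb R$, and it is positive for $|t|<\sqrt{a/n}$. The gradient estimate of Cheng and Yau \cite{CY75} gives $|\nabla\psi|\le C(\psi+a)/\sqrt a$. Integrate this from $o$.

(2) Put $u(t)=\psi(\exp(it\eta)o)$. By Lemma \ref{convex}, the curve $\exp(it\eta)o$, $0\le t\le1$, has length
$$\int_0^1\sqrt{u''/2}\,dt\le\sqrt{u'(1)}\le\sqrt{u(1+\theta)/\theta}.$$
It remains to bound $d$ on $M$. Each point of $M$ is $\exp(s\eta)o$ with $|\eta|\le1$ and $0\le s\le C$. For such an $\eta$ we have $u'(\frac12)\le2m$. So there is $t\in[0,\frac12]$ with $u''(t)\le4m$. Join
$$o,\qquad\exp(it\eta)o,\qquad\exp((s+it)\eta)o,\qquad\exp(s\eta)o$$
by the images of straight segments. Each of the three curves has length at most $C\sqrt m$.

(3) The density is $|h|^2$ for a holomorphic function $h$. By \eqref{approx} and the inequality of arithmetic and geometric means, the Euclidean Laplacian of $\psi\circ\Phi$ is at least $c|h|^{2/n}$. The latter function is subharmonic, and $0\le\psi\circ\Phi<m$. Green's formula gives $c|h(0)|^{2/n}\le m$. A fixed coordinate ball in $B_{1/2}$ then gives $m\ge c$.
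\end{proof}

\subsection{Compactness}

We use the index $j$ for the objects attached to a sequence $(\delta_j,p_j)$.

\begin{prop}\label{compact}
Suppose that the $m_j$ are bounded and that the $\Omega_j$ lie in a fixed compact set. Then, after passing to a subsequence, the following hold.
\begin{enumerate}
\item Let $U$ be the set of points having a neighborhood on which $\psi_j$ is defined and uniformly bounded for large $j$. Then $U$ is admissible.
\item $\varepsilon_j\to\varepsilon_\infty$, and $\psi_j\to\psi_\infty$ smoothly on compact subsets of $U$. The form $\omega_\infty=\ddb\psi_\infty$ is a complete K\"ahler metric on $U$, and $\omega_\infty^n=e^{\varepsilon_\infty\psi_\infty}dV$.
\item If $\varepsilon_\infty=0$, then $U=X$.
\end{enumerate}
\end{prop}

\begin{proof}
For $t\ge\sup m_j$, the domains $\{\psi_j<t\}$ have an admissible limit by Lemma \ref{limit}. The set $U$ is the increasing union of these limits, which gives (1).

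Since $m_j\ge c$, convexity along the rays of \eqref{mostow} shows that for each $t$ the sets $\{\psi_j\le t\}$ lie in a fixed compact set. By Lemma \ref{basic}(1) with $a=1$, the function $\psi_j$ is bounded on $B_{\omega_j}(r)$ in terms of $r$. Hence these balls lie in a compact set depending only on $r$.

Let $\omega_0=\ddb w$. The components of the embedding $go\mapsto gv$ are holomorphic, hence $\omega_j$-harmonic, and they are uniformly bounded on $B_{\omega_j}(r+1)$. The gradient estimate gives ${\rm tr}_{\omega_j}\omega_0\le C(r)$ on $B_{\omega_j}(r)$. Combining this with \eqref{approx}, we get
\begin{equation}\label{equiv}
C(r)^{-1}\omega_0\le\omega_j\le C(r)\omega_0\quad\text{on }B_{\omega_j}(r).
\end{equation}
Since $\omega_j$ is complete, \eqref{equiv} gives $\kappa(r)>0$ such that
\begin{equation}\label{room}
\text{the $\omega_0$-ball of radius $\kappa(r)$ about any point of $B_{\omega_j}(r)$ lies in $B_{\omega_j}(r+1)$.}
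\end{equation}
On such balls, \eqref{equiv}, the $C^{2,\alpha}$-estimate of \cite{Wa} and Schauder theory give uniform interior bounds for all derivatives of $\psi_j$.

Set $d_j=\infty$ outside $D_j$. Pass to a subsequence along which $d_j$ converges in $[0,\infty]$ at each point of a countable dense set. By \eqref{room}, if $\liminf d_j(x)<\infty$, then $d_j$ is uniformly bounded near $x$ for large $j$, and so $x\in U$. Conversely, $d_j$ is locally uniformly bounded on $U$ for large $j$, by Lemma \ref{basic}(2). Thus a further subsequence converges smoothly on $U$, and the limit is a K\"ahler metric satisfying the equation in (2).

Let $x\in U$ be at $\omega_\infty$-distance less than $r$ from $o$. Then $d_j(x)<r$ for large $j$. So $x$ lies in a compact set depending only on $r$, and by \eqref{room} the $\omega_0$-ball of radius $\kappa(r)$ about $x$ lies in $U$. Hence the $\omega_\infty$-balls about $o$ are relatively compact in $U$. This proves (2).

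Now let $\varepsilon_\infty=0$, and suppose $U\ne X$. Put $\fa=\fa(U)$. By \eqref{generate}, $\fq=\fa+\ft$ belongs to $\cQ\cup\{\bar\fl\}$. Let $go\in U$, and write $g=k\exp(i\xi)h$ with $\xi\in\fq^\perp$ and $h\in H_\fq$. The element $h$ is the product of an element of $T^{\mathbb C}$ and an element that stabilizes the preimage of $U$ from the right. So $\exp(i(\xi+\tau))o\in U$ for some $\tau\in\ft$. By Lemma \ref{convex}(2), $\psi_j(\exp(i\xi/2)o)$ is bounded. By Lemma \ref{basic}(2), $\exp(i\xi/4)o\in U$.

If these vectors $\xi$ were unbounded, Lemma \ref{limit} for the constant sequence $U$ would give a unit vector in $\fa\cap\fq^\perp=0$. So they are bounded, and $go\mapsto gv_\fq$ is a bounded non-constant holomorphic map on $U$. But $\omega_\infty$ is complete and Ricci-flat, so bounded harmonic functions on $U$ are constant \cite{CY75}. This contradiction proves (3).
\end{proof}

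\begin{coro}\label{continuous}
For fixed $\delta$, the function $r_{\Omega_{\delta,p}}(\xi)$ is continuous in $(p,\xi)$. Hence $\rho(\Omega_{\delta,p})$ and $\ell_\fq(\Omega_{\delta,p})$ are continuous in $p$.
\end{coro}

\begin{proof}
Let $p_j\to p$. All the $D_j$ lie in $D_{\delta,0}$, and each compact subset of $D_{\delta,p}$ lies in $D_j$ for large $j$. By \eqref{schwarz}, the $\varphi_j$ are uniformly bounded below, and they are locally uniformly bounded above on $D_{\delta,p}$. So $\varepsilon_j$ is bounded below and $m_j$ is bounded.

Apply Proposition \ref{compact}. The open set $U$ contains $D_{\delta,p}$ and lies in its closure, so $U=D_{\delta,p}$. By uniqueness of the complete K\"ahler-Einstein metric, every subsequential limit of $\psi_j$ is the function $\psi$ attached to $(\delta,p)$. Finally, $r_\Omega(\xi)$ is the solution $r>0$ of $\psi(\exp(ir\xi)o)=m$, and the left side is strictly increasing in $r$.
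\end{proof}

\section{A non-collapsing estimate}

A bound on $\rho(\Omega)$ does not directly control $\Omega$ in the directions of $\ft$. In this section we obtain that control from a lower bound for volumes of balls. The same bound will give Euclidean volume growth. The counting argument in Step 3 is in the spirit of \cite{CM}, and it uses the Bergman density bound familiar from \cite{Be}.

\begin{prop}\label{noncollapse}
Fix $R\ge1$. Suppose that $\rho(\Omega_{\delta,p})\le R$ and that $\delta$ is sufficiently small, depending on $R$. Then $m\le C$, the domain $\Omega_{\delta,p}$ lies in a compact set depending only on $R$, and
\begin{equation}\label{volume}
\vol_\omega B_\omega(r)\ge c\,r^{2n}\quad\text{for }\ 0<r\le\sqrt m\,\delta^{-\gamma/8}.
\end{equation}
Here $C$ and $c$ may depend on $R$.
\end{prop}

\begin{proof}
\emph{Step 1. The shape of $\Omega$.} The set $A=\{\tau\in\ft\,|\,\exp(i\tau)o\in\Omega\}$ is convex and symmetric, and it contains the ball of radius $\frac12$. Let $|A|$ be its volume, with $|A|=1$ if $\ft=0$. Put $a=1+\sup_A|\tau|$. Since $\delta w<1$ on $\Omega$, Lemma \ref{growth} gives
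\begin{equation}\label{alog}
a\le C\log(1/\delta).
\end{equation}
By Lemma \ref{convex}(2), every point $k\exp(i(\xi+\tau))o$ of $\Omega$ satisfies
\begin{equation}\label{box}
|\xi|\le2R,\qquad\tau\in A .
\end{equation}
As $dV$ is $T^{\mathbb C}$-invariant, it follows that
\begin{equation}\label{upper}
\int_\Omega dV\le C|A| .
\end{equation}

By John's theorem, $A$ contains a centered ellipsoid of volume at least $c|A|$. Let $\tau_\alpha$ be its semi-axis vectors, and let $\xi_1,\dots,\xi_q$ be a fixed basis of $\fp$. By Lemma \ref{cross}, the map
$$(z,\zeta)\mapsto\exp(z_1\xi_1)\cdots\exp(z_q\xi_q)\exp\Big(\sum\zeta_\alpha\tau_\alpha\Big)o$$
sends a ball of fixed radius in $\mathbb C^n$ into $\Omega$. The pull-back of $dV$ has density at least $c|A|^2$ at $0$. By Lemma \ref{basic}(3),
\begin{equation}\label{jacobian}
|A|^2\le Cm^n .
\end{equation}

\emph{Step 2. A rough bound for $m$.} Regard $\tau$ in \eqref{mostow} as a function on $X$, with components $\tau^\alpha$ in an orthonormal basis of $\ft$. Each $\ddb\tau^\alpha$ is the pull-back of a form on $G/H_{\bar\fl}$. By \eqref{box}, the image of $\Omega$ in $G/H_{\bar\fl}$ lies in a fixed compact set. So, for a large constant $\Lambda$, the function $u=|\tau|^2+\Lambda a\,w_{\bar\fl}$ satisfies
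$$\ddb u\ge2\sum_\alpha i\partial\tau^\alpha\wedge\bar\partial\tau^\alpha+\ddb w_{\bar\fl}\quad\text{on }\Omega .$$
The right side is a positive $T^{\mathbb C}$-invariant form. Hence $(\ddb u)^n\ge c\,dV$ on $\Omega$. Also $u(o)=0$ and $u\le Ca^2$ on $\Omega$.

Let $t=\min\{m,1/\varepsilon\}$. On $\{\psi<t\}$ we have $\omega^n\le e\,dV<(C_0\ddb u)^n$ for a fixed $C_0$. So $\psi-C_0u$ attains its minimum over $\{\psi\le t\}$ on the boundary. Evaluating at $o$ gives $t\le Ca^2$. For small $\delta$, Lemma \ref{epsilon} and \eqref{alog} exclude $t=1/\varepsilon$. Therefore
\begin{equation}\label{rough}
c\le m\le C\log^2(1/\delta),\qquad\varepsilon m\le\delta^{\gamma/2}.
\end{equation}

\emph{Step 3. Proof of \eqref{volume}.} Among the components of the map $go\mapsto gv-v$, choose $n$ functions $f=(f_1,\dots,f_n)$ which are local coordinates at $o$. Let $\mathcal P_\nu$ be the space of polynomials in $f$ of degree at most $\nu$, where $\nu\ge1$. Its dimension $N_\nu$ is at least $\nu^n/n!$. Let $\|P\|_*$ be the sum of the absolute values of the coefficients of $P$. Since $|f|^2\le C/\delta$ on $D$, and by Cauchy's estimates near $o$,
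$$\sup_D|P|^2\le(C/\delta)^\nu\|P\|_*^2,\qquad\int_{B_{1/2}}|P|^2dV\ge C^{-\nu}\|P\|_*^2 .$$

Put $s_0=1/m$ and $s_1=\delta^{\gamma/2}/m$, so that $\varepsilon\le s_1$ by \eqref{rough}. For $s\in[s_1,s_0]$, define a Hermitian form on $\mathcal P_\nu$ by
$$\|P\|_s^2=\int_D|P|^2e^{-\nu sd^2}\,\omega^n .$$
By Bishop's inequality and \eqref{rough}, $\int_De^{-s_1d^2}\omega^n\le Cs_1^{-n}\le\delta^{-C}$. By Lemma \ref{basic}(2), $s_0d^2\le C$ on $B_{1/2}$. Moreover $\omega^n\ge dV$. Therefore
$$\|P\|_{s_1}^2\le\delta^{-C\nu}\|P\|_{s_0}^2 .$$
Let $Z(s)$ be the logarithm of the determinant of $\|\cdot\|_s^2$ in a fixed basis. It is decreasing, and
$$Z(s_1)-Z(s_0)\le C\nu N_\nu\log(1/\delta).$$
The interval $[s_1,\delta^{\gamma/4}/m]$ has logarithmic length $\frac\gamma4\log(1/\delta)$. So it contains an $s$ with $-sZ'(s)\le C_1\nu N_\nu$, where $C_1\ge1$ is independent of $\nu$, $\delta$ and $p$.

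Let $\{P_l\}$ be an orthonormal basis for this $s$, and put $\beta=\sum_l|P_l|^2e^{-\nu sd^2}$. Then
$$\int_D\beta\,\omega^n=N_\nu,\qquad\int_Dsd^2\beta\,\omega^n=-\frac{sZ'(s)}{\nu}\le C_1N_\nu .$$
Thus, with $r_1=\sqrt{2C_1/s}$,
\begin{equation}\label{half}
\int_{B_\omega(r_1)}\beta\,\omega^n\ge N_\nu/2 .
\end{equation}

We claim that $\beta\le C(\nu s)^n$ on $B_\omega(r_1)$ once $\nu$ is large, depending on $\delta$ and $p$. Since $\varepsilon r_1^2\le2C_1$, Laplacian comparison bounds the Laplacian of $d^2$ from above by $C$ on $B_\omega(2r_1)$, in the sense of distributions. As $\log|P|^2$ is subharmonic, the Laplacian of $u=|P|^2e^{-\nu sd^2}$ is at least $-C\nu s\,u$ there. Apply the mean value inequality of \cite{LS} to the subharmonic function $u\cosh(\sqrt{C\nu s}\,t)$ on $B_\omega(2r_1)\times\mathbb R$. It shows that, for $x\in B_\omega(r_1)$, $u(x)$ is at most $C$ times the average of $u$ over the ball of radius $(\nu s)^{-1/2}$ about $x$.

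The points $x$ lie in the compact set $\{s_1d^2\le2C_1\}$, which does not depend on $\nu$. So for large $\nu$ these small balls have volume at least $c(n)(\nu s)^{-n}$. Hence $u(x)\le C(\nu s)^n\|P\|_s^2$. Taking the supremum over $\|P\|_s=1$ proves the claim.

By the claim and \eqref{half}, $\vol_\omega B_\omega(r_1)\ge cs^{-n}\ge c\,r_1^{2n}$. We have $r_1\ge\sqrt m\,\delta^{-\gamma/8}$ and $\varepsilon r_1^2\le2C_1$. So \eqref{volume} follows from the Bishop-Gromov inequality.

\emph{Step 4. Conclusion.} By Lemma \ref{basic}(1) with $a=m$, we have $B_\omega(c\sqrt m)\subset\Omega$. Combining \eqref{volume}, \eqref{rough}, \eqref{upper} and \eqref{jacobian}, we get
$$cm^n\le\int_\Omega\omega^n\le e^{\varepsilon m}\int_\Omega dV\le C|A|\le Cm^{n/2}.$$
Hence $m\le C$ and $|A|\le C$. A convex set of bounded volume that contains a fixed ball has bounded diameter. By \eqref{box}, $\Omega$ lies in a fixed compact set.
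\end{proof}

\section{The complex $\Delta$ and the existence criterion}

\subsection{A non-degenerate member of the family}

\begin{prop}\label{topology}
Assume that $\Delta$ is not contractible. Then there is $R'$ such that, for every $\delta\le\delta_0$, some $p\in C\Delta$ satisfies $\rho(\Omega_{\delta,p})\le R'$.
\end{prop}

\begin{proof}
For each pair $\fq\not\subset\fq'$ in $\cQ$, choose a unit vector $\xi\in\fq\cap\fp$ outside $\fq'$. By Lemma \ref{growth}, there is $R_1$ such that $w_{\fq'}(\exp(iR_1\xi)o)\ge1$ for all these choices. Suppose that $p$ lies in a simplex of $\Delta$ whose largest vertex is $\fq'$. Then $w_{\delta,p}\ge w_{\fq'}$, so $\Omega_{\delta,p}\subset\{w_{\fq'}<1\}$. Hence, for such $p$,
\begin{equation}\label{boundary}
\ell_\fq(\Omega_{\delta,p})>R_1\quad\Longrightarrow\quad\fq\subset\fq' .
\end{equation}

Let $R=\max\{R_0,R_1\}$, and let $R'$ be given by Proposition \ref{long}(2). If $\cQ=\emptyset$, that statement already gives $\rho(\Omega_{\delta,0})\le R'$. Assume now that $\cQ\ne\emptyset$, and that for some $\delta$ we have $\rho(\Omega_{\delta,p})>R'$ for all $p$. Put
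$$a_\fq(p)=\max\{\ell_\fq(\Omega_{\delta,p})-R,\,0\},\qquad a(p)=\max_{\fq\in\cQ}a_\fq(p).$$
These functions are continuous by Corollary \ref{continuous}, and $a>0$ by Proposition \ref{long}(2).

For $0<s<a(p)$, let $\mathfrak j_s(p)$ be the subalgebra generated by the $\fq$ with $a_\fq(p)>s$. By Proposition \ref{long}(1), $\mathfrak j_s(p)\in\cQ$. It decreases as $s$ increases, so its values form a chain. Thus
$$F(p)=\frac1{a(p)}\int_0^{a(p)}[\mathfrak j_s(p)]\,ds$$
is a point of $\Delta$. The sets $\{\fq\,|\,a_\fq(p)>s\}$ and $\{\fq\,|\,a_\fq(p')>s\}$ agree outside a set of $s$ of measure at most $\sum_\fq|a_\fq(p)-a_\fq(p')|$. Therefore $F:C\Delta\to\Delta$ is continuous.

To a simplex of $\Delta$ with largest vertex $\fq'$, assign the subcomplex spanned by the $\fq\subset\fq'$. This subcomplex is a cone, hence contractible, and the assignment preserves inclusions. The subcomplex contains the simplex. By \eqref{boundary}, it also contains the image of the simplex under $F$. By the carrier lemma \cite[Lemma 10.1]{Bj}, $F|_\Delta$ is homotopic to the identity. But $F|_\Delta$ extends to the cone $C\Delta$, so it is null-homotopic. Then $\Delta$ is contractible, a contradiction.
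\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\delta_j\to0$, and let $p_j$ be any parameters for which $\rho(\Omega_{\delta_j,p_j})$ is bounded. Such parameters exist by Proposition \ref{topology}. By Proposition \ref{noncollapse}, the hypotheses of Proposition \ref{compact} hold for large $j$. By Lemma \ref{epsilon}, $\varepsilon_j\to0$. Hence a subsequence of $\psi_j$ converges smoothly, on compact subsets of all of $X$, to an invariant solution $\psi_\infty$ of \eqref{CY}, and $\omega_\infty=\ddb\psi_\infty$ is complete.

For fixed $r$, the balls $B_{\omega_j}(r)$ lie in a fixed compact set. So they lie in $B_{\omega_\infty}(r+1)$ for large $j$. Since $m_j\ge c$, \eqref{volume} gives $\vol_{\omega_\infty}B_{\omega_\infty}(r+1)\ge c\,r^{2n}$ for every $r>0$. This proves the first statement.

Now suppose that $\Delta\ne\emptyset$, and fix $\fq\in\cQ$. We claim that $\rho(\Omega_{\delta,[\fq]})\to\infty$ as $\delta\to0$. Otherwise the preceding argument would apply with $p_j=[\fq]$, and every compact subset of $X$ would lie in $D_j$ for large $j$. This is impossible, since $D_j\subset\{w_\fq<1\}$.

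Fix $s\ge R'$. The cone $C\Delta$ is connected. So by the claim, Proposition \ref{topology} and Corollary \ref{continuous}, for each small $\delta$ there is $p$ with $\rho(\Omega_{\delta,p})=s$. Passing to the limit as above, we obtain a complete invariant solution $\psi^s$ of \eqref{CY} with Euclidean volume growth, such that $\psi^s(o)=0$ and
$$\rho\big(\{\psi^s<\max_{B_1}\psi^s\}\big)=s .$$
Suppose that $\ddb\psi^s=\lambda\,\ddb\psi^{s'}$ for a constant $\lambda>0$. Then $\psi^s-\lambda\psi^{s'}$ is invariant and pluriharmonic. By Lemma \ref{convex}, it is even and affine along each curve $\exp(it\eta)o$, so it vanishes. Hence $s=s'$. The theorem is proved. \qed

\section{Flag manifolds and torus bundles over them}

\subsection{Presentations satisfying \eqref{standard}}

Let $L_0\subset L_1\subsetneq K_0$ be closed subgroups, with $L_0$ normal in $L_1$ and $T=L_1/L_0$ a torus. Suppose that the Lie algebra $\fl_1$ of $L_1$ is its own normalizer in $\fk_0$. Then $K=K_0\times T$ acts on $M=K_0/L_0$, with $T$ acting from the right. The isotropy group is
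$$L=\{(l,lL_0)\ |\ l\in L_1\}.$$
An element of $\fk$ that normalizes $\fl$ projects to an element of $\fk_0$ that normalizes $\fl_1$. So \eqref{standard} holds, with $\bar\fl=\fl_1\oplus\ft$. Moreover $X=K_0^{\mathbb C}/L_0^{\mathbb C}$, and $\cQ$ is identified with the set of ${\rm Ad}(L_1)$-invariant subalgebras strictly between $\fl_1$ and $\fk_0$.

A simply connected compact homogeneous space is $K_0/L_0$ with $K_0$ semisimple and $L_0$ connected. Take $L_1$ to be the preimage of a maximal torus of $N_{K_0}(L_0)/L_0$. The normalizer of $\fl_1$ is the sum of $\fl_1$ and its centralizer, and the centralizer lies in $\fl_1$ because the torus is maximal. Thus every such space has a presentation satisfying \eqref{standard}.

\subsection{Proof of Theorem \ref{examples}}

In case (3), take $L_1=L_0$. A maximal subalgebra of a compact semisimple Lie algebra is not an ideal, so it is its own normalizer. Here $\Delta=\emptyset$.

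For $F_4/Spin(8)$, take $L_1=L_0$. The isotropy representation is the sum of the three inequivalent $8$-dimensional representations of $Spin(8)$. Each summand generates with $\fl_1$ a copy of $\mathfrak{so}(9)$, which is maximal. So $\Delta$ consists of three points.

In the remaining cases, let $L_1$ be the block diagonal subgroup $\prod Sp(n_j)$, $\prod SO(n_j)$ or $S(\prod U(n_j))$. In case (2), $L_0$ contains the commutator subgroup of $L_1$, so $L_1/L_0$ is a torus. The complement of $\fl_1$ in $\fk_0$ is the sum of the off-diagonal blocks $\fp_{jl}$, $1\le j<l\le b$. These are non-trivial, irreducible and pairwise inequivalent $\fl_1$-modules. In particular $\fl_1$ is its own normalizer, and each intermediate subalgebra is the sum of $\fl_1$ and some of the $\fp_{jl}$.

For distinct indices we have $[\fp_{jl},\fp_{lh}]=\fp_{jh}$. So such a sum is a subalgebra exactly when its index pairs define an equivalence relation on $\{1,\dots,b\}$. Thus $\cQ$ is the lattice of partitions of $\{1,\dots,b\}$ with its two extreme elements removed. The reduced Euler characteristic of $\Delta$ is the M\"obius number of this lattice (cf. \cite{Bj}), namely
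$$(-1)^{b-1}(b-1)!\ne0 .$$
Hence $\Delta$ is not contractible, and it is non-empty when $b\ge3$. All the statements now follow from Theorem \ref{main}. \qed

\begin{rem}\label{limits}
The criterion depends on the chosen transitive group, and it is not necessary. For $S^{15}=Spin(9)/Spin(7)$ the complex $\Delta$ is a single point, yet Stenzel's metric is $Spin(9)$-invariant. We do not know whether a complete invariant Ricci-flat K\"ahler metric exists in every case where $\Delta$ is contractible. Our proof also does not identify the tangent cones at infinity of the metrics in Theorem \ref{main}.
\end{rem}

\end{document}
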